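\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\ot}{\otimes}
\newcommand{\cO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\CYB}{CYB}
\DeclareMathOperator{\tr}{tr}

\title{The Classification of Pseudoinvolutive\\ Cotriangular Hopf Algebras}
\author{Claude}
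\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $0$. A cotriangular Hopf algebra over $k$ is called \emph{pseudoinvolutive} if $\tr(S^2|_C)=\dim C$ for all its finite-dimensional subcoalgebras $C$. In [EG1, Theorem 3.3], Etingof and Gelaki showed that these are exactly the twisted function algebras $\cO(G)^J$, where $G$ is a pro-algebraic group and $J$ is a Hopf $2$-cocycle, with the R-form possibly modified by a central element $c\in G$ of order $\le 2$. They recently proved that it is equivalent to ask that $S^2$ be locally unipotent [EG4].

These results do not say what $J$ can be. Its classification is the main problem left open in [EG1, Section 7], where two test questions are asked. Is every $J$ gauge equivalent to a deformation of a cocycle of finite rank (Question 7.1)? If a reductive group has a minimal cocycle, is its identity component a torus (Question 7.2)? The classification is known for finite groups [M, EG2], unipotent groups [EG3] and connected nilpotent groups [G1]. Gelaki has recently treated groups whose identity component is a torus [G2], and those cocycles of connected solvable groups that are trivial on the toral quotient [G3]. He also answered Question 7.2 for deformations of the trivial cocycle [G2].

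In this paper we solve the problem for all $G$. Our main result, stated precisely in Section 3, is a Jordan decomposition for Hopf $2$-cocycles.

\medskip\noindent
{\bf Theorem.} \emph{Every Hopf $2$-cocycle for a pro-algebraic group $G$ over $k$ is gauge equivalent to a product $Q(r)J_0$. Here $J_0$ is a minimal cocycle of a subgroup $H\subset G$ whose identity component is a (pro-)torus, and $Q(r)$ is the universal quantization of a nilpotent $H$-invariant solution $r\in\wedge^2\Lie(G)$ of the classical Yang--Baxter equation. The triple $(H,J_0,r)$ is unique up to conjugation and gauge transformations of $J_0$. If $G$ is algebraic, $J_0$ can be taken to be the product of a bicharacter and a cocycle of a finite subgroup.}
\medskip

This classifies pseudoinvolutive cotriangular Hopf algebras. It also gives positive answers to both questions for all algebraic groups.

The main step is the answer to Question 7.2, in Section 4. We reduce the cocycle modulo a prime. Over a finite field, two of the Frobenius twists of a faithful representation $V$ must have the same braiding with $V$. This forces the reduced cocycle to live on a finite group scheme, to which Jordan's theorem can eventually be applied.

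In Section 5 we degenerate an arbitrary cocycle to one with reductive support, and recover it from the limit by deformation theory. In Section 6 we decompose $J_0$ and answer Question 7.1. We also show there that $\cO(G)^J$ is Noetherian for every algebraic $G$, and give an application to compact groups. Section 7 contains two questions.

\section{Hopf $2$-cocycles}

In this section $\kappa$ is an algebraically closed field of any characteristic, and $G$ is an affine group scheme over $\kappa$.

\subsection{Twists and Supports}

Put $D_m(G)=(\cO(G)^{\ot m})^*$ and $D(G)=D_1(G)$. An element of $D_m(G)$ is the same as a family of operators on the spaces $X_1\ot\cdots\ot X_m$, natural in the finite-dimensional modules $X_i\in\Rep G$. For a closed subgroup scheme $K$ we have $D_m(K)\subset D_m(G)$.

A Hopf $2$-cocycle for $\cO(G)$, or briefly a \emph{twist of $G$}, is an invertible $J\in D_2(G)$ such that
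\[
J_{X\ot Y,Z}(J_{X,Y}\ot1)=J_{X,Y\ot Z}(1\ot J_{Y,Z}),\qquad J_{{\bf 1},X}=J_{X,{\bf 1}}=1.
\]
It makes the forgetful functor a fiber functor $F_J$. (Fiber functors are exact, faithful and monoidal, but need not be symmetric.) A \emph{gauge transformation} is an invertible $x\in D(G)$ with $x_{\bf 1}=1$. It is an isomorphism $F_J\to F_{J^x}$, where $J^x=\Delta(x)J(x\ot x)^{-1}$.

The Hopf algebra $\cO(G)^J$ is the coalgebra $\cO(G)$ with product $\sum J^{-1}(a_1,b_1)a_2b_2J(a_3,b_3)$ and R-form $R^J=J_{21}^{-1}J$. The functor $F_J$ takes the symmetry of $\Rep G$ to ${\rm flip}\circ R^J$. The \emph{components} of a $2$-tensor are its contractions with linear forms on one factor. The twist $J$ is \emph{minimal} if $R^J$ is nondegenerate, that is, if its components are dense in $D(G)$.

We use two standard facts.
\begin{itemize}
\item[(F1)] A dimension-preserving fiber functor on $\Rep G$ is isomorphic to some $F_J$ (cf.\ [EG1, Proposition 4.2.2]). Indeed, it has the form $X\mapsto(X\ot I)^G$ with $I$ injective, and $I$ has the same socle as $\cO(G)$.
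\item[(F2)] A Tannakian category over $\kappa$ has a symmetric fiber functor over $\kappa$, unique up to isomorphism (Deligne; see [Co, \S6.4]).
\end{itemize}

For complex algebraic groups, the next lemma is essentially [G1, Theorem 3.1]. We need it in characteristic $p$ as well.

\begin{lemma}\label{supp}
(i) Every twist of $G$ is gauge equivalent to a minimal twist of a closed subgroup scheme $K$, called its support.

(ii) Let $J,J'$ be minimal twists of $K,K'\subset G$, and let $J'=J^x$ with $x\in D(G)$. Then $x=gy$, where $g\in G(\kappa)$, $gKg^{-1}=K'$ and $y\in D(K)$.

(iii) Let $J$ be a minimal twist of $K\subset GL(V)$, and let $X\in\Rep K$. Then the image of $D(K)$ in $\End X$ is generated as an algebra by the components of $R^J_{V,X}$.
\end{lemma}

\begin{proof}
(i) The left and right radicals of $R^J$ coincide and form a Hopf ideal $I$. Let $\mathcal C$ be the category of finite-dimensional comodules over $\cO(G)^J/I$. We have a symmetric tensor functor $\Phi:\Rep G\to\mathcal C$, and every object of $\mathcal C$ is a subquotient of some $\Phi(X)$.

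Let $E$ be the quotient of the commutative ind-algebra $\Phi(\cO(G))$ by a maximal ideal. The $E$-modules $\Phi(X)\ot E$ are free, and $E$ is a simple module over itself. Hence $Y\ot E$ is free for all $Y\in\mathcal C$, and $Y\mapsto\Hom({\bf 1},Y\ot E)$ is a symmetric fiber functor over the field $\Hom({\bf 1},E)$. By (F2) and [DM, Proposition 2.21], we may identify $\Phi$ with the restriction to a closed subgroup scheme $K$.

By (F1), it remains to show that the functor $F$ on $\mathcal C=\Rep K$ which forgets the $\cO(G)^J/I$-coaction preserves dimensions. Let $Y\in\Rep K$ have dimension $d$. The composition factors of the $GL(Y)$-module $Y^{\ot m}$ embed in the space of degree $m$ polynomials on $\End Y$. So the $K$-module $Y^{\ot m}$ has length at least $d^m/(m+1)^{d^2}$. This length is at most $(\dim F(Y))^m$, whence $\dim F(Y)\ge d$. Equality holds for $Y=\Phi(X)$, and by additivity for all its subquotients.

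(ii) Since $R^{J'}=(x\ot x)R^J(x\ot x)^{-1}$, we have $xD(K)x^{-1}=D(K')$. Therefore the symmetric twist
\[
\Delta(x)^{-1}(x\ot x)=J\,\big((x\ot x)^{-1}J'(x\ot x)\big)^{-1}
\]
lies in $D_2(K)$. By (F2) it equals $\Delta(y)^{-1}(y\ot y)$ for some $y\in D(K)$. Then $g=xy^{-1}$ is grouplike and conjugates $D(K)$ to $D(K')$.

(iii) Up to the order of multiplication, $a\mapsto R^J(a,\cdot)|_X$ is an algebra map from $\cO(K)^J$ onto the image of $D(K)$. The algebra $\cO(K)^J$ is generated by the matrix coefficients of $V$ and $V^*$. Their images are the spans of the components of $R^J_{V,X}$ and of its inverse. The inverse is a polynomial in $R^J_{V,X}$.
\end{proof}

\subsection{The One-Sided Twisted Algebra}

For a twist $J$ of $G$, let $B=\cO(G)_J$ be the space $\cO(G)$ with product $\sum a_1b_1J(a_2,b_2)$. We let $G$ act on $B$ by left translations. These are algebra automorphisms, and $B^G=\kappa$. Let $U_X\in\End X\ot B$ be the matrix of coefficients of $X$. In $\End(X\ot Y)\ot B$ we have
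\begin{equation}\label{UU}
U_XU_Y=U_{X\ot Y}J,\qquad U_YU_X=U_{X\ot Y}J_{21}.
\end{equation}
Taking $Y=X^*$ and applying evaluation and coevaluation shows that $U_X$ is invertible. For the first two parts of the next lemma, compare [G1, Theorem 3.5] and [G3, Theorem 3.2].

\begin{lemma}\label{B}
(i) If $J$ is a minimal twist of $K\subset G$, the center of $B$ consists of the right $K$-invariant functions.

(ii) If $J$ is a minimal twist of $G$, then $B$ is simple.

(iii) Let $x_j\in D(G)$ be linearly independent and let $b_j\in B$. If $\sum_j b_j\cdot(x_jb)=0$ for all $b\in B$, then all $b_j$ are zero.
\end{lemma}

\begin{proof}
By \eqref{UU}, $U_X^{-1}U_YU_X=U_YR^J_{21}$. So for $b\in B$, the entries of $U_X^{-1}bU_X$ are the right translates of $b$ by components of $R^J$. Hence central elements are right $K$-invariant, and the converse is clear.

In (ii), it follows that a nonzero ideal is stable under right translations. It thus contains the entries of a row $\xi U_Y$ with $0\ne\xi\in Y^*$. Multiplying by $U_Y^{-1}$, we see that it contains $1$.

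In (iii), take for $b$ the entries of $U_X$. We get $(\sum_j S(x_j)_X\ot b_j)U_X=0$ for all $X$, and we cancel $U_X$.
\end{proof}

\subsection{R-matrices}\label{Rmat}

Let $\Lambda$ be a commutative ring and $V=\Lambda^n$. Call $R\in\End(V\ot V)$ \emph{admissible} if $\sigma={\rm flip}\circ R$ has the following properties. It is an involutive solution of the braid relation, its partial transpose $V^*\ot V\to V\ot V^*$ is invertible, the resulting categorical dimension of $V$ is $n$, and $\sum_{w\in S_{n+1}}{\rm sgn}(w)\sigma_w=0$ on $V^{\ot(n+1)}$. Admissibility is preserved by ring homomorphisms.

By the presentation of the oriented Brauer category in [BCNR, Theorem 1.1], an admissible $R$ defines a monoidal functor $F_R$ from that category to free $\Lambda$-modules. For a field $\mathbb F$, let $\mathcal T_{\mathbb F}\subset\Rep GL_n$ consist of the direct summands of sums of mixed tensor powers of the standard module. By the fundamental theorems of invariant theory [DP], the map $\mathbb F S_m\to\End_{GL_n}((\mathbb F^n)^{\ot m})$ is onto, and its kernel is generated by the antisymmetrizer on $n+1$ letters. So if $\Lambda$ is an $\mathbb F$-algebra, $F_R$ descends to a monoidal functor from $\mathcal T_{\mathbb F}$ to projective $\Lambda$-modules.

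We have $\mathcal T_k=\Rep GL_n$. If $J$ is a twist of $GL(V)$ over $k$, then $R=R^J_{V,V}$ is admissible, and there is an isomorphism $F_J\cong F_R$ which is the identity on $V$.

\section{The Main Theorem}

For a Lie algebra $\g$ and $r\in\wedge^2\g$, put $\CYB(r)=[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}]$. We fix a universal quantization formula
\[
Q(r)=1+r/2+\sum_{j\ge2}Q_j(r),\qquad Q_j(r)\in U(\g)^{\ot2},
\]
as provided by [EK1, EK2]; see also [EG1, Section 5]. Each $Q_j(r)$ is a linear combination, independent of $\g$, of elements obtained from $r^{\ot j}$ by permuting the factors and multiplying them in two groups. For every commutative $k$-algebra $\Lambda$ and every $r\in\wedge^2\g\ot\Lambda$ with $\CYB(r)=0$, the series $Q(hr)$ is a twist for $(U(\g)\ot\Lambda)[[h]]$.

Call an algebraic group \emph{virtually toral} if its identity component is a torus, and call a pro-algebraic group virtually toral if all its algebraic quotients are. For $G=\varprojlim G_i$, we write $\wedge^2\g$ for $\varprojlim\wedge^2\Lie(G_i)$.

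\begin{defn}\label{datum}
A \emph{datum} for a pro-algebraic group $G$ over $k$ is a triple $(H,J_0,r)$, where $H\subset G$ is a closed virtually toral subgroup, $J_0$ is a minimal twist of $H$, and $r\in(\wedge^2\g)^H$ satisfies $\CYB(r)=0$ and acts nilpotently on $X\ot X$ for all $X\in\Rep G$.

For $g\in G$ and a gauge transformation $y\in D(H)$, we call $gy$ an \emph{equivalence} from $(H,J_0,r)$ to $(gHg^{-1},J_0^{gy},\Ad(g)r)$.
\end{defn}

Products and inverses of equivalences are equivalences. Our main theorem is the following.

\begin{theorem}\label{main}
Let $G$ be a pro-algebraic group over $k$.

(i) For every datum $(H,J_0,r)$, the series $Q(r)$ terminates on each $X\ot Y$, and $Q(r)J_0$ is a twist of $G$. If $G$ is algebraic, its support is the smallest closed subgroup $K(H,r)$ which contains $H$ and whose Lie algebra contains the components of $r$.

(ii) Every twist of $G$ is gauge equivalent to $Q(r)J_0$ for some datum.

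(iii) The gauge transformations from $Q(r)J_0$ to $Q(r')J_0'$ are exactly the equivalences from $(H,J_0,r)$ to $(H',J_0',r')$.
\end{theorem}

By [EG1, Theorem 3.3 and Remark 3.5], pseudoinvolutive cotriangular Hopf algebras correspond bijectively to triples $(G,c,J)$, up to isomorphism and gauge equivalence. Writing $R_c=\frac12(1\ot1+1\ot c+c\ot1-c\ot c)$, we obtain:

\begin{cor}
Isomorphism classes of pseudoinvolutive cotriangular Hopf algebras over $k$ are in bijection with isomorphism classes of triples consisting of a pro-algebraic group $G$, a central element $c\in G$ with $c^2=1$, and an equivalence class of data $(H,J_0,r)$ for $G$. The corresponding Hopf algebra is $(\cO(G)^J,J_{21}^{-1}R_cJ)$ with $J=Q(r)J_0$.
\end{cor}

The next two theorems answer Questions 7.2 and 7.1 of [EG1]. Reductive groups are not assumed to be connected.

\begin{theorem}\label{red}
A reductive algebraic group over $k$ which has a minimal twist is virtually toral.
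\end{theorem}

For a virtually toral algebraic group $H$, the $H$-invariant alternating bicharacters of the character lattice of $H^0$ form a diagonalizable group. Let $\mathcal B(H)$ be its identity component. Each $\beta\in\mathcal B(H)$ is an $H$-invariant twist of $H^0$.

\begin{theorem}\label{def}
Every minimal twist of a virtually toral algebraic group $H$ is gauge equivalent to $\beta J_L$, where $\beta\in\mathcal B(H)$ and $J_L$ is a minimal twist of a finite subgroup $L\subset H$. Consequently, every twist of an algebraic group over $k$ is gauge equivalent to a twist $Q(r)\beta J_L$, and the latter is a deformation of the finite rank twist $J_L$.
\end{theorem}

\begin{remark}
By [M, EG2], the gauge classes of the twists $J_L$ correspond to the classes in $H^2(L,k^\times)$ whose twisted group algebra is simple. So all three factors are given by classical data.
\end{remark}

\section{The Proof of Theorem \ref{red}}

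\subsection{Twists over Finite Fields}

Let $\mathbb F_q$ be a finite field of characteristic $p>n\ge2$, and let $\kappa$ be its algebraic closure.

\begin{prop}\label{finite}
Let $R\in\End(\mathbb F_q^n\ot\mathbb F_q^n)$ be admissible, and suppose that $\dim F_R(\wedge^iV)=\binom ni$ for $i\le n$. Then there is a minimal twist $J$ of a finite subgroup scheme $K\subset GL_n$ over $\kappa$ such that $F_R\cong F_J$ on $\mathcal T_\kappa$.
\end{prop}

\begin{proof}
We first extend $F_R$ to $\Rep GL_n$, by the method of [CEH, \S3.3]. Since $p>n$, the category $\mathcal T$ contains all $\wedge^iV$, so it is the category of tilting modules. Thus $K^b(\mathcal T)\to D^b(\Rep GL_n)$ is a monoidal equivalence. Applying $F_R$ termwise and taking cohomology gives a monoidal functor $F$ from $D^b(\Rep GL_n)$ to graded vector spaces. The Euler characteristic of $F(X)$ is $\dim X$, because this holds for the generators $\wedge^iV$, $\det^{-1}$ of the Grothendieck ring.

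For each $X\in\Rep GL_n$ there is a nonzero tilting module $St$ such that $X\ot St$ is tilting: by Kempf vanishing, any sufficiently large Steinberg module will do. Both $F(St)\ne0$ and $F(X)\ot F(St)$ lie in degree $0$, so $F(X)$ does too. Hence $F$ is a dimension-preserving fiber functor on $\Rep GL_n$. This construction works over $\mathbb F_q$ and commutes with extension of scalars. Over $\kappa$, (F1) and Lemma \ref{supp}(i) give $F\cong F_J$ for a minimal twist $J$ of some $K\subset GL_n$.

Now let $V^{(j)}$ be the $j$-th Frobenius twist of $V$, on which $(g_{ab})$ acts by $(g_{ab}^{p^j})$. It is defined over $\mathbb F_q$ and has dimension $n$. So $F$ takes the symmetry $V\ot V^{(j)}\to V^{(j)}\ot V$ to an $n^2\times n^2$ matrix over $\mathbb F_q$. There are only finitely many such matrices. Hence for some $i<j$ there is a linear isomorphism $V^{(i)}\to V^{(j)}$ which intertwines $R^J_{V,V^{(i)}}$ and $R^J_{V,V^{(j)}}$. By Lemma \ref{supp}(iii), applied to $V^{(i)}\oplus V^{(j)}$, it is $K$-linear.

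Therefore, in $\cO(K)$, each $g_{ab}^{p^j}$ is a linear combination of the $g_{cd}^{p^i}$. So the $g_{ab}$ generate a finite-dimensional subalgebra. This subalgebra then contains $\det^{-1}$, and so equals $\cO(K)$.
\end{proof}

\subsection{Finite Group Schemes with a Minimal Twist}

Let $j(n)$ be a Jordan constant: each finite subgroup of $GL_n(k)$ has an abelian normal subgroup of index at most $j(n)$. The same bound holds for finite subgroups of $GL_n(\kappa)$ of order prime to $p$, since their representations lift to characteristic $0$.

\begin{prop}\label{central}
Let $K\subset GL_n$ be a finite group scheme over $\kappa$ which has a minimal twist.

(i) $\Lie K$ has no nonzero $K$-stable Lie subalgebra with nondegenerate Killing form.

(ii) If $K^0$ is diagonalizable, every simple $K$-module has dimension at most $n!\,j(n)^2$.
\end{prop}

\begin{proof}
By Lemma \ref{B}(ii), the algebra $B$ of the twist is a matrix algebra. So its derivations and automorphisms are inner.

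(i) Let $\mathfrak a$ be such a subalgebra, with a basis $x_i$ orthonormal for the Killing form. Then $\sum_i[x_i,[x_i,x]]=x$ for $x\in\mathfrak a$. Let $\tilde x\in B/\kappa$ be the element which implements the action of $x$ on $B$. The formula
\[
\mu(x)=\sum_i\big[\tilde x_i,\widetilde{[x_i,x]}\big]
\]
defines a $K$-equivariant map $\mu:\mathfrak a\to B$ with $[\mu(x),b]=xb$. The element $C=\sum_i\mu(x_i)^2$ is $K$-invariant, hence a scalar. So for all $b\in B$,
\[
0=b\cdot C-C\cdot b=\Big(\sum_ix_i^2\Big)b-2\sum_i\mu(x_i)\cdot(x_ib).
\]
As $p>2$, the restricted PBW theorem shows that $\sum x_i^2$ and the $x_i$ are linearly independent in $D(K)$. This contradicts Lemma \ref{B}(iii).

(ii) Let $Z$ be the centralizer of $K^0$ in $K(\kappa)$. Its index is at most $n!$, since $K(\kappa)$ permutes the weights of $K^0$ on $\kappa^n$. For $g\in K(\kappa)$, choose a unit $u_g\in B$ with $u_gbu_g^{-1}=gb$. If $g\in Z$, then $K^0$ acts on the line $\kappa u_g$ by a character. This defines a homomorphism from $Z$ to the character group of $K^0$, which is an abelian $p$-group. Its kernel $N$ is normal in $K(\kappa)$.

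Suppose that $N$ has an element of order $p$, and let $h$ run over its conjugacy class in $K(\kappa)$. There is a unique normalization with $u_h^p=1$. With it, $\sum_hu_h$ is invariant under $K^0$ and $K(\kappa)$, so it is a scalar $a$. Multiplying by $b$ on the left gives $\sum_hu_h\cdot(h^{-1}b)=ab$ for all $b$, contrary to Lemma \ref{B}(iii). Thus $|N|$ is prime to $p$.

By the theorems of Jordan and Chermak--Delgado [I, Theorem 1.41], $N$ has a characteristic abelian subgroup $N_1$ of index at most $j(n)^2$. A Sylow $p$-subgroup $P$ of $Z$ is isomorphic to $Z/N$, so it is abelian. It permutes the weights of $N_1$ on $\kappa^n$, and does so trivially because $p>n$. Hence $P$ centralizes $N_1$. So $K^0N_1P$ is a commutative subgroup scheme of index at most $n!\,j(n)^2$. A simple $K$-module contains a line stable under this subgroup scheme, and is spanned by the $K(\kappa)$-translates of that line.
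\end{proof}

\subsection{Reduction Modulo $p$}

We now prove Theorem \ref{red}. Let $J$ be a minimal twist of a reductive group $G\subset GL(V)$. Put $n=\dim V$ and $R=R^J_{V,V}$, and suppose that $\s=[\g,\g]\ne0$.

Write $\s=\bigoplus\s_i$ as a sum of simple $G$-modules. The $\s_i$ are semisimple ideals and are pairwise nonisomorphic $G$-modules. Choose a further simple $G$-module $W$, not isomorphic to any of them, with $\dim W>n!\,j(n)^2$. The $\s_i\subset V\ot V^*$ and $W$ are the images of orthogonal $G$-invariant idempotents in a sum of mixed tensor powers of $V$.

Since $GL(V)/G$ is affine, there is a vector $v$ in a sum $M$ of mixed tensor powers which has stabilizer $G$ and a closed $GL(V)$-orbit. We append the above idempotents to $v$ as additional coordinates; this preserves both properties. The orbit is the zero set of an equivariant polynomial map $P(w)=\sum_dP_d(w^{\ot d})$, where the $P_d$ are $GL(V)$-morphisms between sums of mixed tensor powers.

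Regard $v$ as a $G$-morphism ${\bf 1}\to M$, and let $\tau=F_J(v)\in F_R(M)$. Then:
\begin{itemize}
\item[(a)] The map $\tau:F_R({\bf 1})\to F_R(M)$ commutes with the braidings with $V$.
\item[(b)] $\sum_dF_R(P_d)\tau^{\ot d}=0$.
\item[(c)] On the sum of the images of the idempotents recorded in $\tau$, the components of the braiding with $V$ generate an algebra of dimension $\sum_i(\dim\s_i)^2+(\dim W)^2$.
\end{itemize}
Here (c) follows from Lemma \ref{supp}(iii).

Choose a finitely generated subring $\Lambda\subset k$ containing $1/n!$, over which $R$ is admissible and $v$, $\tau$ and the $P_d$ are defined (the $P_d$ as combinations of Brauer diagrams). Denote by a bar the specialization along a homomorphism from $\Lambda$ to an algebraically closed field. After enlarging $\Lambda$, the following hold for all such homomorphisms, by the usual spreading out from the generic fiber.
\begin{itemize}
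\item The zero set of $\bar P$ is the $GL_n$-orbit of $\bar v$.
\item Each $\bar\s_i$ is a Lie algebra with nondegenerate Killing form.
\item An open subgroup of the stabilizer scheme $\bar G$ of $\bar v$ has a homomorphism to a torus whose kernel has Lie algebra $\bar\s$. (Spread out $G^0\to G^0/[G^0,G^0]$.)
\item The dimension in (c) does not drop.
\end{itemize}

Specialize at a maximal ideal of $\Lambda$. The residue field is a finite field of characteristic $p>n$. Ranks of idempotents are preserved, so Proposition \ref{finite} applies to $\bar R$. It gives a finite group scheme $K$ with a minimal twist $J'$, and an isomorphism $F_{\bar R}\cong F_{J'}$.

This isomorphism takes $\bar\tau$ to a vector $v'\in\bar M$. By (a) and Lemma \ref{supp}(iii), $v'$ is $K$-invariant. Then (b) says that $\bar P(v')=0$. After conjugating $K$ and $J'$, we may therefore assume that $v'=\bar v$, so that $K\subset\bar G$. By (c), the $K$-modules $\bar\s_i$ and $\bar W$ are simple and pairwise nonisomorphic.

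It follows that $\Lie K\cap\bar\s$ is the sum of some of the $\bar\s_i$. By Proposition \ref{central}(i) it is zero. An infinitesimal group scheme with zero Lie algebra is trivial, so $K^0$ embeds in a torus and is diagonalizable. Now Proposition \ref{central}(ii) contradicts the simplicity of $\bar W$. \qed

\section{The Proof of Theorem \ref{main}}

\subsection{The Deformation Complex}

In this subsection $G$ is algebraic, $H\subset G$ is virtually toral, $T=H^0$, and $J_0$ is a minimal twist of $H$. Let $B=\cO(H)_{J_0}$. For $b\in B$, the elements $U_XbU_X^{-1}$ are natural in $X\in\Rep H$. So they define a linear map $\cO(H)\to B$, $a\mapsto a\triangleright b$. By \eqref{UU}, this is an action of the commutative algebra $\cO(H)$ on $B$, known as the Miyashita--Ulbrich action. It is $H$-equivariant for the conjugation action on $\cO(H)$. Let $\m\subset\cO(H)$ be the augmentation ideal.

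\begin{lemma}\label{MU}
If $b\in B$ is killed by a power of $\m$, then $b\in k$.
\end{lemma}

\begin{proof}
The elements killed by $\m$ are the central ones, and these are scalars by Lemma \ref{B}(i). By induction it suffices to treat the case $\m\triangleright b\subset k$. Then
\[
U_XbU_X^{-1}=1\ot b+x_X\ot1,
\]
where $x\in D(H)$ vanishes on $1$ and $\m^2$. Thus $x\in\Lie T$. The map $b\mapsto x$ is $T$-equivariant with kernel $k$, so $b\in B^T$ by complete reducibility. The algebra $B^T$ is finite-dimensional, so $b$ has a minimal polynomial. By the displayed formula, its finite set of roots is stable under translation by each eigenvalue of $x_X$. Hence the semisimple element $x$ is zero, and $b$ is central.
\end{proof}

Define $\partial_i:D_m(G)\to D_{m+1}(G)$ as follows. For $1\le i\le m$, the map $\partial_i$ is $\Delta$ in the $i$-th factor. With $X=X_1\ot\cdots\ot X_m$, put
\[
\partial_0z=(J_0)_{Y,X}(1\ot z)(J_0)_{Y,X}^{-1},\qquad \partial_{m+1}z=(J_0)_{X,Y}(z\ot1)(J_0)_{X,Y}^{-1}.
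\]
With $d=\sum(-1)^i\partial_i$, this is the Davydov--Yetter complex of $F_{J_0}$. On the subcomplex $D_\bullet(G)^H$ of elements commuting with the diagonal action of $H$, the factors $J_0$ cancel and $d$ is the usual cobar differential. In particular, the alternating sum over permutations, $\Alt$, kills the coboundaries of this subcomplex.

\begin{lemma}\label{coh}
The inclusions $(\wedge^\bullet\g)^H\subset D_\bullet(G)^H\subset D_\bullet(G)$ are quasi-isomorphisms, where the first complex has zero differential. In particular, every $1$-cocycle lies in $\g^H$.
\end{lemma}

\begin{proof}
For $z\in D_m(G)$ put $\hat z=U_XzU_X^{-1}$. This is an $H$-invariant element of $\End X\ot B$. Conversely, if $w$ is invariant, then $U_X^{-1}wU_X$ has entries in $B^H=k$. So $z\mapsto\hat z$ identifies $D_m(G)$ with $\Hom_H(\cO(G)^{\ot m},B)$, and $D_m(G)^H$ with $\Hom_H(\cO(G)^{\ot m},k)$. By \eqref{UU},
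\[
\widehat{\partial_0z}=U_Y\hat zU_Y^{-1},\qquad\widehat{\partial_{m+1}z}=\hat z\ot1.
\]
Thus our complex is the bar complex. Since $H$ is reductive, it computes $\Ext^\bullet(k,B)$ in the category of $H$-equivariant $\cO(G)$-modules, where $\cO(G)$ acts on $B$ through $\triangleright$. The subcomplex computes $\Ext^\bullet(k,k)$, which is $(\wedge^\bullet\g)^H$ by the Hochschild--Kostant--Rosenberg theorem.

The algebra $\cO(G)^H$ preserves the $H$-isotypic components of $B$, which are finite-dimensional. So $B$ is the direct sum of its generalized eigenspaces for $\cO(G)^H$, and these are equivariant submodules. The common zeros in $H$ of the augmentation ideal of $\cO(G)^H$ are unipotent, so the only one is $1$. By Lemma \ref{MU}, the summand belonging to the counit is therefore $k$.

On any other summand, some element of $\cO(G)^H$ which kills $k$ acts invertibly. So $\Ext^\bullet(k,-)$ vanishes on that summand. Finally, $\Ext^\bullet(k,-)$ commutes with direct sums, as $\cO(G)$ is Noetherian.
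\end{proof}

\subsection{Existence for $GL(V)$}

A cocharacter $\lambda$ of $GL(V)$ grades every $GL(V)$-module. It acts on $D_m(GL(V))$ by diagonal conjugation. The \emph{$\lambda$-filtration} of a module consists of the sums of its weight spaces of weight $\ge j$.

We use the Hilbert--Mumford theorem in the following form [K, Theorem 1.4]. For a vector in a representation of a reductive group, there is a cocharacter for which the vector has nonnegative weights and its weight $0$ part has a closed orbit.

\begin{lemma}\label{closed}
Let $H\subset GL(V)$ be reductive, with centralizer $Z$. If $\rho\in\End V\ot\End V$ has a closed $Z$-orbit, then the algebra $E$ generated by $H$ and the left and right components of $\rho$ is semisimple.
\end{lemma}

\begin{proof}
Split a composition series of the $E$-module $V$ in an $H$-invariant way. This gives a cocharacter of $Z$ for which $E$ has nonnegative weights. Taking the weight $0$ part is an algebra map $\pi:E\to\End V$ which fixes $H$ and has kernel ${\rm rad}\,E$. The element $(\pi\ot\pi)\rho$ is a limit of $Z$-conjugates of $\rho$, so it is $Z$-conjugate to $\rho$. Its components lie in $\pi(E)$. Hence $\dim E\le\dim\pi(E)$, and ${\rm rad}\,E=0$.
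\end{proof}

\begin{lemma}\label{contr}
For every datum $(H,J_0,r)$ for $GL(V)$, there is a cocharacter centralizing $H$ for which $r$ has positive weights. We call such a cocharacter contracting.
\end{lemma}

\begin{proof}
Apply the Hilbert--Mumford theorem to $r$ and the centralizer of $H$. The weight $0$ part $r_0$ is $H$-invariant and nilpotent, and $\CYB(r_0)=0$. Its components span a Lie algebra $\mathfrak l$ normalized by $H$. The radical of the associative algebra generated by $\mathfrak l$ is $H$-stable, so it generates a nilpotent ideal of the algebra $E$ of Lemma \ref{closed} (for $\rho=r_0$). It is therefore zero.

Thus $V$ is a semisimple $\mathfrak l$-module, and $\mathfrak l$ is reductive. By a theorem of Drinfeld [EG1, Theorem 6.6], a reductive Lie algebra spanned by the components of a skew solution of the classical Yang--Baxter equation is abelian. So $r_0$ is diagonalizable. Being nilpotent, it is zero.
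\end{proof}

It follows that $Q(r)$ terminates, and is unipotent, on every product of two $GL(V)$-modules. If the datum lies in $G\subset GL(V)$, the same holds for $G$-modules, which are subquotients of $GL(V)$-modules. So $Q(r)$ is a twist. It commutes with the diagonal action of $D(H)$. Hence $Q(r)J_0$ is a twist, and an equivalence of data is a gauge transformation between the corresponding twists. These assertions pass at once to pro-algebraic groups.

The inductive part of the next proof adapts Drinfeld's classification of formal twists [Dr]; compare also [EG3].

\begin{prop}\label{normal}
Let $J$ be a twist of $GL(V)$ and $R=R^J_{V,V}$. Let $\lambda_1,\dots,\lambda_s$ be commuting cocharacters for which $R=\sum_{\alpha\in\mathbb N^s}R_\alpha$ has nonnegative weights, and suppose that $R_0$ has a closed $GL(V)$-orbit. Then there are a datum $(H,J_0,r)$, commuting cocharacters $\mu_1,\dots,\mu_s$ centralizing $H$, and a gauge transformation $x$, such that:

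(i) $J^x=Q(r)J_0$, and $R^{J_0}_{V,V}$ is conjugate to $R_0$;

(ii) the weights of $r$ for $(\mu_1,\dots,\mu_s)$ lie in $\mathbb N^s\setminus\{0\}$;

(iii) $x_V$ takes the $\lambda_i$-filtration of $V$ to the $\mu_i$-filtration for each $i$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $\Lambda=k[t_1,\dots,t_s]$ and $R(t)=\sum t^\alpha R_\alpha$. For $t\in(k^\times)^s$, the operator $R(t)$ is conjugate to $R$. In particular the determinant of the partial transpose of ${\rm flip}\circ R(t)$ is a nonzero constant. So $R(t)$ is admissible over $\Lambda$.

Grade $V\ot\Lambda$ by $\mathbb Z^s$, using the weights on $V$ and $\deg t^\alpha=-\alpha$. Then $R(t)$ has degree $0$. So $F_{R(t)}$ takes values in graded projective, hence graded free, $\Lambda$-modules. Since $\Rep GL(V)$ is semisimple, there is a graded isomorphism of linear functors $F_{R(t)}\cong F_{R_0}\ot\Lambda$ which is the identity at $t=0$ and on $V$. Set $t=(1,\dots,1)$. This identifies $F_J$ with the graded linear functor $F_{R_0}$, equipped with a tensor structure whose homogeneous parts have degrees in $\mathbb N^s$. The part of degree $0$ is the tensor structure of $F_{R_0}$.

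In particular $F_{R_0}$ preserves dimensions. So $F_{R_0}\cong F_{J_0}$ for a minimal twist $J_0$ of some $H\subset GL(V)$. By Lemma \ref{closed} for the trivial group and Lemma \ref{supp}(iii), $V$ is a semisimple $H$-module. Thus $H$ is reductive, and by Theorem \ref{red} it is virtually toral.

Transport the $s$ gradings to $F_{J_0}$. Their degree operators belong to $D(GL(V))$. They are $1$-cocycles, because the gradings are compatible with $J_0$. By Lemma \ref{coh} they lie in $\mathfrak{gl}(V)^H$, so the gradings come from cocharacters $\mu_i$ centralizing $H$. We have thus found a gauge transformation satisfying (iii) which takes $J$ to $PJ_0$, where $P-1$ has weights in $\mathbb N^s\setminus\{0\}$.

\emph{Step 2.} By the \emph{order} of a homogeneous element we mean its weight for $\mu=\mu_1\cdots\mu_s$. The twist equation for $PJ_0$ reads
\[
\delta(P):=\partial_1P\,\partial_3P-\partial_2P\,\partial_0P=0.
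\]
If $\eta$ has order $m>0$, the gauge transformation $1+\eta$ replaces $P$ by $P-d\eta$, modulo terms of order $>m$.

For $H$-invariant $r$, the element $\delta(Q(r))$ is the usual defect in the twist equation for $Q(r)$. Write it as $\sum_{j\ge2}\delta_j(r)$, with $\delta_j$ homogeneous of degree $j$ in $r$. Since $Q$ quantizes solutions over every commutative algebra, the coordinates of $\delta_j(r)$ lie in the ideal generated by the coordinates of $\CYB(r)$. Substituting $\Ad(\mu(t))r$ for $r$ and counting powers of $t$ gives the following.
\begin{itemize}
\item[$(*)$] If $r$ has orders $\ge1$ and $\CYB(r)$ has orders $\ge m$, then $\delta_2(r)$ has orders $\ge m$, and $\delta_j(r)$ has orders $>m$ for $j\ge3$.
\end{itemize}
Also, $\delta_2(r)=\frac14\big((r_{13}+r_{23})r_{12}-(r_{12}+r_{13})r_{23}\big)-dQ_2(r)$, so $\Alt\delta_2(r)=-\CYB(r)$.

Assume inductively that $r\in(\wedge^2\mathfrak{gl}(V))^H$ has weights in $\mathbb N^s\setminus\{0\}$, and that $\CYB(r)$ and $P-Q(r)$ have orders $\ge m$. For $m=1$ take $r=0$. Let $\xi$ and $\varphi$ be the order $m$ parts of $P-Q(r)$ and $\delta(Q(r))$. The equation $\delta(P)=0$ gives $\varphi=d\xi$. As $\varphi$ is $H$-invariant, Lemma \ref{coh} shows that it is a coboundary in the invariant subcomplex. So $\Alt\varphi=0$, and by $(*)$ the order $m$ part of $\CYB(r)$ vanishes. Applying $(*)$ with $m+1$, we get $\varphi=0$.

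Thus $d\xi=0$, and Lemma \ref{coh} gives $\xi=r_m/2+d\eta$ with $r_m\in(\wedge^2\mathfrak{gl}(V))^H$. Since $d$ preserves weights, we can take $r_m$ and $\eta$ of order $m$ and with weights in $\mathbb N^s$. Apply the gauge transformation $1+\eta$ and replace $r$ by $r+r_m$. This completes the inductive step.

For large $m$ we have $r_m=0$, and $\eta$ acts by zero on any given module. So the process converges. The gauge transformations used preserve all the $\mu_i$-filtrations.
\end{proof}

By the Hilbert--Mumford theorem, the proposition applies with $s=1$ to every twist. This proves Theorem \ref{main}(ii) for $GL(V)$.

\subsection{The Support}

\begin{prop}\label{support}
For every datum $(H,J_0,r)$ for $GL(V)$, the twist $J=Q(r)J_0$ is a minimal twist of $K=K(H,r)$.
\end{prop}

\begin{proof}
Clearly $J\in D_2(K)$. Let $X\in\Rep GL(V)$, and let $Y\subset X$ be a subspace such that $R^J_{W,X}$ preserves $W\ot Y$ for all $W$. We claim that $Y$ is stable under $H$ and the components of $r$, hence under $K$.

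The claim implies the proposition. Indeed, for any module $X'$, take $X=\End X'$ with the action by left multiplication, and take for $Y$ the subalgebra formed by the components of $R^J$. It contains $1$, so it contains the image of $K$. Thus the components of $R^J$ are dense in $D(K)$.

Let $\lambda$ be contracting and put $r(t)=\Ad(\lambda(t))r$, which is divisible by $t$. The family $\lambda(t)Y$ extends to a direct summand $Y(t)$ of $X[[t]]$. The operator
\[
R(t)=(J_0)_{21}^{-1}\,Q(r(t))_{21}^{-1}\,Q(r(t))\,J_0
\]
preserves $W\ot Y(t)$. It suffices to show, by induction on $m$, that $Y(t)$ is stable under $H$ and the components of $r(t)$ modulo $t^m$. For $m=1$, the space $Y_0=Y(0)$ is $H$-stable because $J_0$ is minimal.

Assume the statement for $m$, and work modulo $t^{m+1}$. As $H$ is reductive, there is an $H$-linear automorphism $\gamma\equiv1\pmod t$ of $X[[t]]$ such that $Y'=\gamma Y_0[[t]]$ agrees with $Y(t)$ modulo $t^m$. Then $Y(t)$ is the graph over $Y'$ of $t^mf$, for some linear map $f:Y_0\to X/Y_0$. The map $W\ot Y'\to W\ot X[[t]]/Y'$ induced by $r(t)$ has the form $t^m\rho$, where $\rho:W\ot Y_0\to W\ot X/Y_0$ is $H$-linear.

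Let $\mathfrak p$ be the algebra of endomorphisms preserving $Y'$. Modulo $t^m$, the skew tensor $r(t)$ maps into $\End W\ot\mathfrak p$ when one leg acts on $X$, and into $\mathfrak p\ot\mathfrak p$ when both do. Since $t$ divides $r(t)$, an expression multilinear in at least two copies of $r(t)$ depends, modulo $t^{m+1}$, only on the copies modulo $t^m$. So $Q_j(r(t))$ and $Q_j(r(t))_{21}$ preserve $W\ot Y'$ for $j\ge2$. The condition that $R(t)$ preserve $W\ot Y(t)$ therefore becomes
\[
(J_0)_{21}^{-1}\rho J_0+R^{J_0}(1\ot f)=(1\ot f)R^{J_0},
\]
that is,
\[
\rho+J_0(1\ot f)J_0^{-1}=(J_0)_{21}(1\ot f)(J_0)_{21}^{-1}.
\]
Put $\hat f=U_{X/Y_0}fU_{Y_0}^{-1}$, a matrix over $B=\cO(H)_{J_0}$. By \eqref{UU}, the last equation reads
\[
\rho+U_W\hat fU_W^{-1}=1\ot\hat f.
\]
So $\m$ maps the entries of $\hat f$ into $k$. By Lemma \ref{MU}, these entries are scalars. Hence $\rho=0$. Moreover $\hat f$ is $H$-invariant, so $f=\hat f$ is $H$-linear. This proves the statement for $m+1$.
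\end{proof}

\begin{cor}\label{ss}
Let $(H,J_0,r)$ be a datum for $GL(V)$.

(i) If $Q(r)J_0$ has virtually toral support, then $r=0$.

(ii) The $GL(V)$-orbit of $R^{J_0}_{V,V}$ is closed.
\end{cor}

\begin{proof}
In (i), the components of $r$ lie in the Lie algebra of a torus, so $r$ is both semisimple and nilpotent. For (ii), apply the Hilbert--Mumford theorem and Proposition \ref{normal} to the twist $J_0$. It is gauge equivalent to some $Q(r')J_0'$, where $R^{J_0'}_{V,V}$ has a closed orbit. By (i), $r'=0$.
\end{proof}

\subsection{Uniqueness for $GL(V)$}

\begin{prop}\label{unique}
Theorem \ref{main}(iii) holds for $GL(V)$.
\end{prop}

\begin{proof}
Let $x$ take $J=Q(r)J_0$ to $J'=Q(r')J_0'$. We begin with an observation. Suppose that $J$ and $J'$ have nonnegative weights for cocharacters $\lambda$ and $\lambda'$ respectively, and that $x_V$ takes the $\lambda$-filtration to the $\lambda'$-filtration. Since $x$ is monoidal, the same is true on $V^*$, on tensor products and on direct summands, hence on all modules. So ${\rm gr}\,x$ is a gauge transformation between the weight $0$ parts of $J$ and $J'$.

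\emph{Step 1.} Suppose that there are such $\lambda,\lambda'$ which are contracting. Then ${\rm gr}\,x$ takes $J_0$ to $J_0'$. By Lemma \ref{supp}(ii) it has the form $gy$ with $y\in D(H)$. Transforming the first datum by this equivalence, we may assume that $H=H'$, $J_0=J_0'$, $\lambda=\lambda'$, and that $x-1$ has positive weights.

Suppose $x\ne1$, and let $\eta$ be the lowest part of $x-1$, of weight $m$. Then $Q(r')\equiv Q(r)-d\eta$ modulo weights $>m$. So $r$ and $r'$ agree in weights $<m$, and $(r_m-r'_m)/2=d\eta$. By Lemma \ref{coh}, $d\eta=0$ and $\eta\in\mathfrak{gl}(V)^H$. Replace $r$ by $\Ad(e^\eta)r$ and $x$ by $xe^{-\eta}$. This increases $m$. Since $\mathfrak{gl}(V)$ has finitely many weights, we reach $x=1$ after finitely many steps, and then $r=r'$. So the original $x$ was an equivalence.

\emph{Step 2.} In general, choose any contracting $\lambda,\lambda'$. Consider the $\lambda$-filtration of $V$ and the preimage under $x_V$ of the $\lambda'$-filtration. Any two filtrations of a vector space have a common splitting, so they are defined by commuting cocharacters $\lambda_1,\lambda_2$. The operator $R=R^J_{V,V}$ preserves both induced filtrations of $V\ot V$, so its weights lie in $\mathbb N^2$. Its part of $\lambda_1$-weight $0$ is conjugate to $R^{J_0}_{V,V}$, whose orbit is closed by Corollary \ref{ss}(ii). Hence $R_0$ lies in that orbit.

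Proposition \ref{normal} now gives a datum $(H'',J_0'',r'')$, cocharacters $\mu_1,\mu_2$, and $x''$ with $J^{x''}=Q(r'')J''_0$. Let $r''_0$ be the part of $r''$ of $\mu_1$-weight $0$. Then $(H'',J_0'',r_0'')$ is a datum, and by the observation $Q(r_0'')J_0''$ is gauge equivalent to $J_0$. By Corollary \ref{ss}(i), $r_0''=0$. So $\mu_1$ is contracting, and by symmetry so is $\mu_2$. Step 1 shows that $x''$ and $x''x^{-1}$ are equivalences. Hence so is $x$.
\end{proof}

\subsection{The General Case}

Let $G\subset GL(V)$ be algebraic. Part (i) of Theorem \ref{main} has been proved. For (ii), we may assume that $J$ is a minimal twist of some $K\subset G$. We know that $J=(Q(r)J_0)^x$ for a datum for $GL(V)$. By Proposition \ref{support} and Lemma \ref{supp}(ii), we can write $x=yg$ with $gK(H,r)g^{-1}=K$ and $y\in D(K)$. So the conjugate of the datum by $g$ lies in $G$, and $y$ takes its twist to $J$. For (iii), Proposition \ref{unique} writes the given $x\in D(G)$ as $gy$ with $g\in GL(V)$ and $y\in D(H)$. Then $g\in GL(V)\cap D(G)=G$.

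To pass to the limit, we note that the decomposition is canonical. For a twist $J=(Q(r)J_0)^x$ of an algebraic group, put
\[
J_{\rm ss}=J_0^x,\qquad\rho(J)=\Delta(x)\,r\,\Delta(x)^{-1}.
\]
By (iii), these depend only on $J$. The same formulas hold if $J_0$ is a nonminimal twist of $H$, because gauge transformations in $D(H)$ fix $r$. Hence $J_{\rm ss}$ and $\rho(J)$ are compatible with group homomorphisms and gauge transformations. They are therefore defined for twists of any $G=\varprojlim G_i$.

A gauge transformation from $Q(r)J_0$ to $Q(r')J_0'$ thus takes $J_0$ to $J_0'$ and $r$ to $r'$. By Lemma \ref{supp}(ii), it is an equivalence. This proves (iii).

For (ii), we may assume that $J_{\rm ss}$ is a minimal twist of a subgroup $H\subset G$. Let $X\in\Rep G$. The image of $D(H)$ in $\End X$ is spanned by finitely many components of $R^{J_{\rm ss}}$. Take $j$ large, and write the image $J_j$ of $J$ in $G_j$ as $(Q(r')J_0')^x$, for a datum $(H',J_0',r')$. Then the image of $D(H)$ in $\End X$ is the conjugate by $x_X$ of the image of $D(H')$. This has two consequences.

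First, taking $X$ to be a tensor product, we see that $\rho(J)$ is $H$-invariant.

Second, let $V$ be a faithful $G_i$-module of dimension $n$. A virtually toral subgroup of $GL(V)$ is the closure of an increasing union of finite subgroups, so its simple modules have dimension at most $j(n)$. Hence all the $H$-modules $V^{\ot m}$ are semisimple, with constituents of dimension at most $j(n)$. It follows that the image $H_i$ of $H$ in $G_i$ is virtually toral.

Choose $y\in D(H_i)$ such that $(J_i)_{\rm ss}^y$ is a minimal twist of a subgroup of $H_i$. By the algebraic case and Lemma \ref{supp}(ii), we have $J_i^y=Q(r_i)(J_i)_{\rm ss}^y$ for a datum with third entry $r_i$. Here $r_i=\rho(J_i^y)=\rho(J_i)$, since $\rho(J_i)$ is $H_i$-invariant. Undoing $y$ gives $J_i=Q(r_i)(J_i)_{\rm ss}$. The $r_i$ form a compatible family $r$. So $(H,J_{\rm ss},r)$ is a datum and $J=Q(r)J_{\rm ss}$. This completes the proof of Theorem \ref{main}. \qed

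\section{The Toral Part and Applications}

\subsection{The Proof of Theorem \ref{def}}

Let $J_0$ be a minimal twist of $H$, let $T=H^0$, and let $\widehat T$ be its character lattice. Left translations by $T$ grade the simple algebra $B=\cO(H)_{J_0}$ by $\widehat T$, and all degrees occur. We first describe $B$ up to Morita equivalence; a description of this kind is also used in [G2].

The algebra $B_0$ is a one-sided twist of $\cO(H/T)$, so it is semisimple [M]. Let $e\in B_0$ be a primitive idempotent. The algebra $eBe$ is simple and its degree $0$ part is $ke$, so its nonzero homogeneous elements are invertible. Thus it is a twisted group algebra of a subgroup $\Gamma\subset\widehat T$, with an alternating commutator bicharacter $q$. Since $1\in BeB$, finitely many cosets of $\Gamma$ cover $\widehat T$.

If $e'\in B_0$ is another primitive idempotent, simplicity gives homogeneous $a\in e'Be$ and $b\in eBe'$ with $ba=e$ and $ab=e'$. So $(\Gamma,q)$ does not depend on $e$, and is therefore $H$-invariant.

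For sufficiently divisible $N$, the bicharacter $q_N(\chi,\psi)=q(N\chi,N\psi)$ is defined on $\widehat T$ and lies in the torus $\mathcal B(H)$. Choose $\beta\in\mathcal B(H)$ with $\beta^{2N^2}=q_N$. The algebra $B'$ of the twist $\beta^{-1}J_0$ is obtained from $B$ by multiplying the product on $B_\chi\ot B_\psi$ by $\beta(\chi,\psi)^{-1}$. So $eB'e$ has commutator bicharacter $q\beta^{-2}$. This is trivial on $N\widehat T\times N\widehat T$, hence on $N^2\widehat T\times\Gamma$. Since $B'eB'=B'$, the graded centers of $B'$ and $eB'e$ are isomorphic. So $B'$ has nonzero central elements in all degrees from $N^2\widehat T$.

Let $L$ be the support of $\beta^{-1}J_0$. Gauge transformations do not change the graded algebra $B'$ up to isomorphism. By Lemma \ref{B}(i), each $\chi\in N^2\widehat T$ is thus the weight of a nonzero function on $H/L$. So $\chi$ is trivial on one of the finitely many $H$-conjugates of the subtorus $L^0\subset T$. A lattice is not covered by finitely many sublattices of smaller rank, so $L^0=1$.

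Thus $\beta^{-1}J_0=J_L^y$ with $L$ finite and $y\in D(H)$. As $\beta$ is $H$-invariant, $J_0=(\beta J_L)^y$. By Theorem \ref{main}, every twist of an algebraic group is then gauge equivalent to some $Q(r)\beta J_L$.

Finally, the twists $Q(hr)\beta'J_L$, for $(h,\beta')\in\mathbb A^1\times\mathcal B(H)$, form a regular family. Pull it back to the normalization of an irreducible curve through $(0,1)$ and $(1,\beta)$. This exhibits $Q(r)\beta J_L$ as a deformation of $J_L$ in the sense of [EG1, Section 6]. \qed

\subsection{Two Applications}

The following was known for connected nilpotent groups and, for $\cO(G)_J$, for connected solvable groups; see [G3] and the references there.

\begin{cor}
For every algebraic group $G$ over $k$ and every twist $J$, the algebras $\cO(G)^J$ and $\cO(G)_J$ are left and right Noetherian.
\end{cor}

\begin{proof}
For a $G$-algebra $C$, let $C_J$ be $C$ with its product precomposed with $J$. Both algebras have this form for $C=\cO(G)$; for the first, use the group $G\times G$ and the twists $(S\ot S)(J^{-1})$ and $J$. So it suffices to show that $C_J$ is Noetherian whenever $C$ is commutative and finitely generated. We may assume that $C={\rm Sym}(V)$ with $V$ faithful, and that $J=Q(r)\beta J_L$.

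The algebra $C_\beta$ is a skew polynomial ring on which $L$ acts. Its ring of invariants is Noetherian, and $C_\beta$ is finite over this ring on both sides [Mo]. Twisting by $J_L$ does not change multiplication by invariants, so $C_{\beta J_L}$ is Noetherian. It is the associated graded algebra of $C_J$ for the filtration given by a contracting cocharacter, and this filtration is finite on each ${\rm Sym}^mV$. Hence the $\mathbb N$-graded algebra $C_J$ satisfies the ascending chain condition on graded one-sided ideals, and so is Noetherian.
\end{proof}

\begin{cor}
If a compact Lie group acts ergodically and with full multiplicity on a von Neumann factor, then its identity component is a torus.
\end{cor}

\begin{proof}
Let $G$ be the complexification of the group. By [W], the dense subalgebra of finite vectors of the action is $\cO(G)_J$ for a unitary twist $J$. Since $(R^J)^*=R^J_{21}$, the components of $R^J$ act on each unitary module by a $*$-algebra, which is semisimple. So the support $K$ of $J$ is reductive, and $G/K$ is affine. By Lemma \ref{B}(i), the center of $\cO(G)_J$ is isomorphic to $\cO(G/K)$. It is trivial, so $K=G$, and Theorem \ref{red} applies.
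\end{proof}

\section{Questions}

Our results do not cover cotriangular Hopf algebras which fail to be pseudoinvolutive, nor do they give a classification in positive characteristic.

\begin{question}
Is there an analog of Theorem \ref{main} for affine supergroups? Our proof uses tilting modules for $GL_n$ and the semisimplicity of $\Rep GL_n$ in characteristic $0$, so it does not carry over directly.
\end{question}

\begin{question}
Proposition \ref{finite} points to finite group schemes as the essential case over $\overline{\mathbb F}_p$. Which finite group schemes have a minimal twist?
\end{question}

\end{document}
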